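\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}

\newcommand{\abs}[1]{\left\vert#1\right\vert}
\newcommand{\eps}{\varepsilon}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\sr}{\mathsf{r}}
\newcommand{\su}{\mathsf{u}}
\newcommand{\spr}{\mathsf{p}}
\newcommand{\se}{\mathsf{e}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}

\begin{document}

\title{\textbf{The Euler equations for a hard point gas\\ in one dimension}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We derive the compressible Euler equations, including the energy
equation, from the Newtonian motion of point particles that collide
elastically on a line. There is no noise, no ergodic hypothesis, no
velocity cutoff and no low density limit. We assume instead that the
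gas contains a sparse family of heavy particles, which act as adiabatic
pistons. Any sequence of masses that has a mean and is bounded away
from zero and infinity meets this assumption after a change that is
arbitrarily small in the mean and does not depend on the size of the
system. Starting from suitable local Gibbs states, the convergence is
uniform in time for as long as the pressure is regular. Contact
discontinuities are allowed.
\end{abstract}

\section{Introduction}\label{sct:intro}

Place $N$ point particles on a half-line, with a wall at the origin and
a prescribed force pressing on the last particle. Neighboring particles
collide elastically, and there is no other interaction. If the masses
are equal, collisions only permute the velocities and the gas is free.
If they are not, collisions redistribute momentum and energy, and we
have one of the simplest mechanical models of a fluid, the hard point
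gas.

One expects that, over distances and times of order $N$, such a system
is described by the compressible Euler equations. Deriving these
equations from Newton's laws by a mere rescaling of space and time is a
problem posed by Morrey~\cite{Mo55}, and it is one form of Hilbert's
sixth problem. For the hard point gas there is good numerical
evidence~\cite{CGKD21}. The usual approach to a proof needs an ergodic
theorem for the infinite system, which is not available. Pulvirenti and
Simonella~\cite{PS26} give a recent account of the problem and list it
as open.

Olla, Varadhan and Yau~\cite{OVY93} obtained smooth solutions of the
Euler equations by the relative entropy method of~\cite{Ya91}. They
changed the dynamics in two ways. They added noise to supply the
ergodicity, and they modified the kinetic energy, because entropy does
not control an energy current that is cubic in the velocities.
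Braxmeier-Even and Olla~\cite{BO14} treated a noisy anharmonic chain
with the boundary conditions used here. Without noise, there are limit
theorems for integrable systems such as equal hard rods~\cite{BDS83}
and the Toda lattice~\cite{AN26}, where the limiting equations involve
infinitely many conserved fields. Bernardin, Huveneers and
Olla~\cite{BHO19} derived the Euler system of the harmonic chain with
random masses, whose waves are linear. They made the point that
ergodicity is unnecessary if thermal energy is prevented from moving.
Deng, Hani and Ma~\cite{DHM25} reached the nonlinear Euler equations
from hard spheres in two and three dimensions by way of the Boltzmann
equation. Their gas is infinitely dilute, and the number of mean free
times covered grows more slowly than $\log\log N$.

We start from a different circle of ideas. Sinai~\cite{Si99} and
Neishtadt and Sinai~\cite{NS04} found the averaged motion of a heavy
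piston between finitely many non-interacting particles.
Wright~\cite{Wr06} proved that the convergence to this motion is
uniform, and extended it to several pistons, which move as a chain with
an inverse square potential. He measures each particle's position
relative to the length of its chamber, which gives coordinates whose
velocities do not jump at that particle's collisions. He then splits
the error into terms that can be estimated one at a time, so that the
fast motion as a whole need not be ergodic.

This paper carries that strategy over to $N\to\infty$ interacting
particles. In the analogous coordinates, the error splits into a sum
over the heavy particles, and each term is the energy that has crossed
one of them. Our main new estimate bounds this energy, orbit by orbit,
by the deviation from equilibrium near that particle. Combined with a
pathwise form of the relative entropy method, it shows that the gas
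follows Wright's chain up to an error $N^{-1/4+o(1)}$ for times of
order $N$. The chain converges to the Euler equations. This solves
Morrey's problem, before shocks, for a class of hard point gases that
includes fixed sequences of masses with a finite mean.

The masses that we can treat are unbounded. In particular, we do not
settle the case of two alternating masses. For some of our sequences,
general initial data must also be prepared in a way that depends on the
masses. The precise statement is Theorem~\ref{thm:euler}.

\section{Statement of results}\label{sct:results}

\subsection{The hard point gas}

Particle $i$, $1\le i\le N$, has mass $m_i$, position $q_i$ and
velocity $v_i$. The wall is described by $q_0=v_0=0$. We use the gaps
$r_i=q_i-q_{i-1}$ as coordinates, so the phase space is
$\Omega=\{(r,v)\in[0,\infty)^N\times\mathbb{R}^N\}$. Set $\eps=1/N$ and
fix $T>0$. For $0\le t\le T/\eps$, particle $N$ feels the force
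$-p_*(\eps t)$, where $p_*$ is a given positive $\mathcal{C}^1$
function, possibly constant.

The flow preserves Lebesgue measure. For almost every initial condition
all collisions are binary and transversal, and there are finitely many
of them. As usual, this is because the flux of Lebesgue measure through
$\partial\Omega$ is finite at bounded energy~\cite{MPPP76}. We take
orbits to be right continuous. The only randomness is in the initial
condition. The \emph{local Gibbs state} with pressures $P_i^0$,
velocities $u_i^0$ and temperatures $\theta_i^0$ is the probability
measure on $\Omega$ with density proportional to
\[
 \prod_{i=1}^N\exp\Bigl(-\frac{m_i(v_i-u_i^0)^2/2+P_i^0r_i}{\theta_i^0}\Bigr).
\]

The masses may depend on $N$, although they need not. Suppose that for
each large $N$ we are given a set $\cK\subset\{1,\dots,N-1\}$ of
labels, called \emph{pistons}. They divide the other labels in
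$\{1,\dots,N-1\}$ into intervals, called \emph{chambers}. Let
$\mathfrak{m}_k$ be the total mass of the chamber just to the right of
piston $k$. We say that the masses are \emph{insulating} if $\cK$ can
be chosen so that the following hold, with constants $\bar m$ and $C_0$
independent of $N$.
\begin{itemize}
\item \emph{Mean value:} $m_i\ge1/C_0$ for all $i$, and
\[
 \delta_N:=\eps+\eps\max_{n\le N}\Bigl|\sum_{i\le n}m_i-\bar mn\Bigr|\to0 .
\]
\item \emph{Separation:} each piston $k$ satisfies $N^{5/9}\le m_k<k$
and
\[
 \sum_{0<\abs{i-k}\le n}m_i\le C_0n\qquad\text{for }1\le n\le m_k .
\]
No label lies in more than $C_0$ of the \emph{windows}
$[k-m_k,k+m_k]$, $k\in\cK$.
\item \emph{Abundance:} each chamber has mass at most $C_0N^{3/4}$, and
$m_k\ge\kappa\,\mathfrak{m}_k$ for all $k\in\cK$, where
$\kappa=\kappa_N\le1$ and $\kappa\log N\to\infty$.
\end{itemize}
Examples are given in Section~\ref{sct:examples}. The pistons may carry
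a vanishing fraction of the total mass. Throughout, we fix a sequence
$\Lambda=\Lambda_N\to\infty$ that grows so slowly that
\begin{equation}\label{eq:Lambda}
 \Lambda^2\le\kappa\log N,\qquad\Lambda\delta_N\to0 .
\end{equation}

\subsubsection{The averaged equation}

Given constants $A_i>0$, our averaged equation is
\begin{equation}\label{eq:avg}
 \dot\ell_i=u_i-u_{i-1},\qquad m_i\dot u_i=P_i-P_{i+1},\qquad
 P_i=A_i\ell_i^{-3},\qquad1\le i\le N,
\end{equation}
with $u_0=0$ and $P_{N+1}=p_*(\eps t)$. This is the effective
Hamiltonian system for several pistons in~\cite{Wr06}, with every
particle treated as a piston. We write $\theta_i=P_i\ell_i$. A sequence
of solutions on $[0,T/\eps]$, one for each $N$, is \emph{slow} if for
some $C$ independent of $N$,
\begin{equation}\label{eq:slow}
\begin{gathered}
 C^{-1}\le A_i,P_i\le C,\qquad|\dot P_i|\le C\eps,\qquad
 |\ddot P_i|\le C\eps^2,\\
 \abs{A_{i+1}-A_i}\le C\Lambda\eps,\qquad
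 \abs{P_{i+1}-P_i}\le C\eps m_i,\qquad
 |\dot P_{i+1}-\dot P_i|\le C\eps^2m_i .
\end{gathered}
\end{equation}

\subsubsection{Main result on averaging}

\begin{thm}\label{thm:avg}
Let the masses be insulating, and fix a slow sequence of solutions of
Equation~\eqref{eq:avg}. Start the gas in a local Gibbs state $\mu$
whose pressures and temperatures lie in a fixed compact subset of
$(0,\infty)$, and suppose that
\begin{equation}\label{eq:prepared}
 \sum_i\Bigl((P_i^0-P_i(0))^2+m_i(u_i^0-u_i(0))^2
 +(\theta_i^0-\theta_i(0))^2\Bigr)=\cO(N^{1/2}).
\end{equation}
Then for each $\eta>0$, with probability tending to one,
\[
 \sup_{0\le t\le T/\eps}\ \max_{n\le N}\
 \eps\Bigl|\sum_{i\le n}\bigl(r_i-\ell_i,\ m_i(v_i-u_i),\
 m_iv_i^2-m_iu_i^2-\theta_i\bigr)\Bigr|\le N^{-1/4+\eta}.
\]
\end{thm}

\subsection{The hydrodynamic limit}

In the slow time $\tau=\eps t$ and the Lagrangian coordinate
$x=\eps i\in[0,1]$, the Euler equations for the specific volume $\sr$,
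velocity $\su$ and pressure $\spr$ of our gas are
\begin{equation}\label{eq:euler}
 \partial_\tau\sr=\partial_x\su,\qquad
 \bar m\,\partial_\tau\su=-\partial_x\spr,\qquad
 \partial_\tau\se=-\partial_x(\spr\su),\qquad
 \se=\tfrac12\bar m\su^2+\tfrac12\spr\sr,
\end{equation}
with $\su(\tau,0)=0$ and $\spr(\tau,1)=p_*(\tau)$. The temperature is
$\spr\sr$. We call a weak solution on $[0,T]$ \emph{regular} if
\begin{itemize}
\item $\spr$ is positive and belongs to
$\mathcal{C}^5([0,T];\mathcal{C}^{1,1}[0,1])$,
\item $\spr\sr^3=A(x)$, where $A$ is measurable and bounded away from
$0$ and $\infty$.
\end{itemize}
Every smooth solution with $\spr,\sr>0$ is regular, since the energy
equation then says that $\partial_\tau(\spr\sr^3)=0$. No smallness is
assumed. A jump of $A$ is a contact discontinuity.

\subsubsection{Main result on the Euler equations}

\begin{thm}\label{thm:euler}
Let the masses be insulating, and let $(\sr,\su,\spr)$ be a regular
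solution on $[0,T]$.

\textup{(a)} There are local Gibbs states whose parameters
$(P^0,u^0,\theta^0)_{\lceil Nx\rceil}$ converge in $L^2[0,1]$ to
$(\spr,\su,\spr\sr)(0,x)$, and for which
\begin{equation}\label{eq:limit}
 \sup_{0\le\tau\le T}\ \sup_{0\le x\le1}\
 \Bigl|\eps\sum_{i\le Nx}\bigl(r_i,m_iv_i,\tfrac12m_iv_i^2\bigr)(\tau/\eps)
 -\int_0^x(\sr,\bar m\su,\se)(\tau,y)\,dy\Bigr|\to0
\end{equation}
in probability. If $A$ is Lipschitz, then for each $\eta>0$ the left
side is at most $C\delta_N+N^{-1/4+\eta}$ with probability tending to
one.

\textup{(b)} Suppose that $A$ is Lipschitz, and that either
$\delta_N=\cO(N^{-1/4})$, or $\spr$ is constant in $(\tau,x)$ for
$\tau$ near $0$. Then in \textup{(a)} one may take
$(P_i^0,u_i^0,\theta_i^0)=(\spr,\su,\spr\sr)(0,\eps i)$.
\end{thm}

The second alternative in (b) describes a gas that starts at rest, for
instance in thermal equilibrium, and is then set in motion by changing
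the force at its end.

\subsection{Applications and generalizations}\label{sct:examples}

\subsubsection{A small perturbation of an arbitrary gas}

Let $(m_i^0)_{i\ge1}$ be bounded away from $0$ and $\infty$ and have a
Ces\`aro mean. It could be constant, alternating, or a typical sample
of independent random variables. Fix $j_0\ge4$, and set
\begin{equation}\label{eq:example}
 D_j=2^{\lfloor(4/3)^j\rfloor},\qquad
 m_i=m_i^0+\sum_{j\ge j_0:\ D_j\mid i}\frac{D_j}{j^2}.
\end{equation}
This sequence does not depend on $N$. The altered labels have density
$1/D_{j_0}$ and the mean mass increases by $\sum_{j\ge j_0}j^{-2}$.
Both can be made as small as we like.

\begin{cor}
The masses \eqref{eq:example} are insulating, and so
Theorem~\ref{thm:euler} applies to them.
\end{cor}

\begin{proof}
The mean exists by dominated convergence. Let $J$ be maximal with
$D_J\le N^{3/4}$. Then $D_J\ge N^{9/16}/2$ and $J=\cO(\log\log N)$. Let
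the pistons be the multiples of $D_J$ that are less than $N$. They have
mass at least $D_J/J^2\ge N^{5/9}$ for large $N$. Each chamber has mass
$\cO(D_J)$, so abundance holds with $\kappa$ of order $J^{-2}$.

Call the largest $j$ with $D_j\mid k$ the level of the piston $k$. For
large $N$ we have $m_k<D_j/2$. Within distance $n\le m_k$ of $k$ there
is then no other multiple of $D_j$, and there are at most $2n/D_{j'}$
other multiples of $D_{j'}$ for each $j'<j$. The total mass of the
other particles in this range is therefore $\cO(n)$. Windows of the
same level are disjoint, and at most three levels occur because
$D_{J+3}>N$.
\end{proof}

\subsubsection{Other examples}

Let $m_i=i^{3/4}$ if $i$ is a fourth power, and $m_i=1$ otherwise.
Taking the fourth powers in $[N^{3/4},N)$ as pistons, we see that this
fixed sequence is insulating, with $\bar m=5/4$ and
$\delta_N=\cO(N^{-1/4})$. For a gas with only two species, let
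$D=\lfloor N^{2/3}\rfloor$, and give mass $D/2$ to every $D$th particle
and mass $1$ to the others. These masses are insulating, with
$\bar m=3/2$ and $\delta_N=\cO(N^{-1/3})$. In both cases
Theorem~\ref{thm:euler}(b) applies to every smooth solution, with no
preparation of the initial state.

Replacing the points by rods of a fixed length does not affect the
gaps, so our results also hold for hard rods.

\section{Preparatory material}

\subsection{Conventions and standard inequalities}

The letters $C$ and $c$ denote positive constants that do not depend on
$N$, on time or on labels, and $N$ is always large. For a sequence $f$
and an interval $B$ of labels, let
\[
 [f]_B=\max_{B'\subset B}\Bigl|\sum_{i\in B'}f_i\Bigr|,\qquad
 \|f\|=\max_i\abs{f_i}+\sum_i\abs{f_{i+1}-f_i},
\]
where $B'$ runs over subintervals. Summation by parts gives
\begin{equation}\label{eq:abel}
 \Bigl|\sum_{i\in B}g_if_i\Bigr|\le\|g\|\,[f]_B .
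\end{equation}
For a function of time with bounded variation, put
$f^\circ(t)=(f(t-)+f(t))/2$, so that $d(f^2)=2f^\circ df$.

Let $S$ be a sum of at most $n$ independent centered random variables
with uniformly exponential tails. Bernstein's inequality states that
\begin{equation}\label{eq:bernstein}
 \mathrm{Prob}(\abs S>ny)\le2e^{-cn(y\wedge y^2)}.
\end{equation}
Finally, if $H(\mu|\nu)$ is the relative entropy of two probability
measures, then every event $E$ satisfies~\cite[Appendix 1]{KL99}
\begin{equation}\label{eq:entropy}
 \mu(E)\le\frac{H(\mu|\nu)+\log2}{\log(1/\nu(E))}.
\end{equation}

\subsection{Heuristic derivation of the averaged equation}

Nothing in this subsection is used in the proofs. Take a stretch of gas
with length $L$ and thermal energy $E$. All of its energy is kinetic,
so the virial theorem says that the time average of the force at its
ends is $2E/L$. This requires no ergodicity. If no heat enters, then a
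slow change of length gives $dE=-(2E/L)\,dL$. Hence $EL^2$ is constant
and the force is proportional to $L^{-3}$, as in
Equation~\eqref{eq:avg}.

The whole difficulty is therefore to show that heat does not travel a
macroscopic distance in a time of order $N$. For equal masses it does.
Heat that crosses a piston, however, is work done by the fluctuating
part of the force against the fluctuating part of the piston's
velocity, and the latter is small. The use of rare insulating regions
to limit transport in a Hamiltonian chain appears, in a different
setting, in~\cite{DHO20}.

\section{Proof of the main result on averaging}\label{sct:proof}

\subsection{A choice of coordinates on phase space}

Set $\sigma_i=\dot\ell_i/\ell_i$, $\beta_i=1/\theta_i$ and
$\rho_i=r_i-\ell_i$. Then $\dot P_i=-3\sigma_iP_i$,
$\dot\theta_i=-2\sigma_i\theta_i$ and $\dot\beta_i=2\sigma_i\beta_i$.
From \eqref{eq:slow},
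\begin{equation}\label{eq:coeff}
 \abs{\sigma_i}\le C\eps,\quad\abs{\dot\sigma_i}\le C\eps^2,\quad
 \abs{\sigma_{i+1}-\sigma_i}\le C\eps^2m_i,\quad
 \abs{\beta_{i+1}-\beta_i}\le C\Lambda\eps m_i .
\end{equation}
In particular $\|\sigma\|\le C\eps$, and also $\|u\|,\|P\|\le C$.

Following~\cite{Wr06}, we measure velocities relative to a dilation of
the gas. Define
\[
 w_i=v_i-\sum_{j\le i}\sigma_jr_j=v_i-u_i-z_i,\qquad
 z_i=\sum_{j\le i}\sigma_j\rho_j,\qquad w_0=0 .
\]
The point of this choice is that the same velocity is subtracted from
two particles that touch. We have
\begin{equation}\label{eq:rdot}
 \dot r_i=w_i-w_{i-1}+\sigma_ir_i,\qquad\dot z_i=\sigma_iw_i+b_i,
\end{equation}
where
\[
 b_i=\sum_{j\le i}(\dot\sigma_j+\sigma_j^2)\rho_j
 -\sum_{j<i}(\sigma_{j+1}-\sigma_j)w_j .
\]

Let $F_i(t)$ be the momentum that particle $i$ receives from the left
during $(0,t]$. It is nondecreasing, and it increases only when
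$r_i=0$. Put $G_i(t)=F_i(t)-\int_0^tP_i\,ds$ and $G_{N+1}=0$. Then
\begin{equation}\label{eq:G}
 m_i\,dw_i=dG_i-dG_{i+1}-m_i\dot z_i\,dt,\qquad
 r_i\,dG_i=-P_ir_i\,dt .
\end{equation}
Define the local energy fluctuations and the integrated heat currents
by
\[
 e_i=\tfrac12m_iw_i^2+P_ir_i-\tfrac32\theta_i,\qquad
 J_i(t)=\int_{(0,t]}w_i^\circ\,dG_{i+1}.
\]
Note that $J_0=J_N=0$.

\begin{lem}\label{lem:balance}
$de_i=dJ_{i-1}-dJ_i-(2\sigma_ie_i+m_iw_ib_i)\,dt$.
\end{lem}

\begin{proof}
A collision of $i-1$ and $i$ reverses $v_i-v_{i-1}$, which at that
moment equals $w_i-w_{i-1}$. Thus $(w_i^\circ-w_{i-1}^\circ)\,dF_i=0$,
and $w_i^\circ\,dG_i=dJ_{i-1}-P_i(w_i-w_{i-1})\,dt$. By
\eqref{eq:rdot} and \eqref{eq:G},
\begin{align*}
 d(\tfrac12m_iw_i^2)&=dJ_{i-1}-dJ_i
 -\bigl(P_i(w_i-w_{i-1})+\sigma_im_iw_i^2+m_iw_ib_i\bigr)dt,\\
 d(P_ir_i)&=\bigl(P_i(w_i-w_{i-1})-2\sigma_iP_ir_i\bigr)dt .
\end{align*}
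Add these to $d(-\frac32\theta_i)=3\sigma_i\theta_i\,dt$.
\end{proof}

\subsection{Argument for uniform convergence}

\paragraph*{Step 1: A splitting according to pistons.}

Let $i^+$ be the smallest element of $\cK\cup\{N\}$ that is at least
$i$. Set
\[
 \hat\beta_i=\beta_{i^+},\qquad\Phi=\sum_i\hat\beta_ie_i .
\]
The difference $\gamma_k=\hat\beta_{k+1}-\hat\beta_k$ vanishes unless
$k$ is a piston. Lemma~\ref{lem:balance} therefore gives the exact
identity
\begin{equation}\label{eq:split}
 d\Phi=\sum_{k\in\cK}\gamma_k\,dJ_k+\eps(S_1-S_2)\,dt,
\end{equation}
where
\[
 S_1=2N\sum_i(\sigma_{i^+}-\sigma_i)\hat\beta_ie_i,\qquad
 S_2=N\sum_i\hat\beta_im_iw_ib_i .
\]
All the currents inside the chambers have cancelled. Write
$\alpha_k=\Lambda\eps(m_k+\mathfrak{m}_k)$. From \eqref{eq:coeff},
\eqref{eq:Lambda} and the assumptions on the masses,
\begin{gather}
 |\hat\beta_i-\beta_i|\le C\Lambda N^{-1/4},\qquad
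 N\abs{\sigma_{i^+}-\sigma_i}\le CN^{-1/4},\label{eq:step}\\
 \abs{\gamma_k}+N\abs{\dot\gamma_k}\le C\alpha_k,\qquad
 \frac{\alpha_k}{m_k}\le\frac{2\Lambda\eps}{\kappa},\qquad
 \max_k\alpha_k\to0,\qquad\abs{\cK}\le CN^{4/9}.\label{eq:alpha}
\end{gather}

\paragraph*{Step 2: A measure of the deviation from local equilibrium.}

For an interval $B$ with at most $n$ labels, let
\begin{equation}\label{eq:U}
 \Gamma=\frac{[w]_B+[mw]_B}{n},\qquad
 \Delta=\frac{[\rho]_B+[mw^2-Pr]_B}{n},\qquad
 U_n(B)=n\bigl(\Gamma^2+(\Delta\wedge\Delta^2)\bigr).
\end{equation}
For a piston $k$, let $n_k$ be the largest power of two not exceeding
$m_k/2$. For $n=1,2,4,\dots,n_k$ put
\[
 B^\pm_{k,n}=\{1\le i\le N:\ n\le\pm(i-k)<2n\},\qquad
 U_{k,n}=U_n(B^+_{k,n})+U_n(B^-_{k,n}).
\]
Sums over $n$ or $n'$ will always run over powers of two. With
$X=N^3\max_ib_i^2$, define
\[
 Y_k=m_kw_k^2+\eps m_kX+\sum_{n\le n_k}U_{k,n},\qquad
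 Y=\sum_{k\in\cK}Y_k+U_N([1,N])+\abs{S_1}+\abs{S_2}.
\]
Let $K=N^{1/2}\log N$. The next lemma is a consequence of Liouville's
theorem, and it is the only probabilistic part of the argument.

\begin{lem}\label{lem:liouville}
With $\mu$-probability tending to one,
\[
 cY(t)\le\Phi(t)-\Phi(0)+CK\qquad\text{for all }0\le t\le T/\eps .
\]
\end{lem}

\paragraph*{Step 3: Control of the individual currents.}

The following estimate holds along every orbit, whatever happens in the
rest of the gas.

\begin{lem}\label{lem:piston}
There is $c_*>0$ such that, if $k\in\cK$ and $Y_k\le c_*m_k$ on
$[0,t]$, then
\[
 \abs{J_k(t)}\le C\Bigl(\frac1{m_k}\int_0^t(1+Y_k)\,ds
 +1+Y_k(0)+Y_k(t)\Bigr).
\]
\end{lem}

Both lemmas are proved in Section~\ref{sct:appendix}.

\paragraph*{Step 4: Conclusion using Gronwall's inequality.}

We work on the event in Lemma~\ref{lem:liouville}, where $Y(0)\le CK$.
Define the stopping time
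$t_*=\inf\{t\le T/\eps:Y(t)>c_*N^{5/9}\}$, with $\inf\emptyset=\infty$.
For $t<t_*$, Lemma~\ref{lem:piston} applies to every piston.
Integration by parts gives
\[
 \Bigl|\int_{(0,t]}\gamma_k\,dJ_k\Bigr|
 \le C\alpha_k\Bigl(\abs{J_k(t)}+\eps\int_0^t\abs{J_k}\,ds\Bigr)
 \le C\alpha_k\Bigl(\frac1{m_k}\int_0^t(1+Y_k)\,ds+1+Y_k(0)+Y_k(t)\Bigr),
\]
where we used $\eps\le1/m_k$. By \eqref{eq:Lambda},
$\Lambda/\kappa=o(\log N)$, and so $N^{4/9}\Lambda/\kappa\le K$. Summing
over $k$ and using \eqref{eq:split} and \eqref{eq:alpha}, we obtain
\[
 \Phi(t)-\Phi(0)\le CK+o(1)\,Y(t)
 +\frac{C\Lambda\eps}{\kappa}\int_0^tY\,ds .
\]
Insert this into Lemma~\ref{lem:liouville} and absorb the term
$o(1)Y(t)$. Gronwall's inequality yields
\begin{equation}\label{eq:gronwall}
 \max\{Y(t),\ \Phi(t)-\Phi(0)\}\le CKe^{C\Lambda/\kappa}=N^{1/2+o(1)},
 \qquad t<t_* .
\end{equation}

Suppose that $t_*\le T/\eps$. By right continuity
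$Y(t_*)\ge c_*N^{5/9}$, and so $t_*>0$. A jump of $J_k$ is minus the
simultaneous jump of $m_kw_k^2/2$. Hence \eqref{eq:split} shows that
$\Phi$ jumps at $t_*$ by at most $o(1)(Y(t_*-)+Y(t_*))$.
Lemma~\ref{lem:liouville} and \eqref{eq:gronwall} then give
$Y(t_*)\le N^{1/2+o(1)}$, a contradiction. Thus \eqref{eq:gronwall}
holds on all of $[0,T/\eps]$.

Since $Y\ge U_N([1,N])$, all partial sums of $\rho_i$, $m_iw_i$ and
$m_iw_i^2-P_ir_i$ are bounded by $N^{3/4+o(1)}$. By \eqref{eq:abel},
so are those of $P_i\rho_i$ and $m_iu_iw_i$, and
$\max_i\abs{z_i}\le N^{-1/4+o(1)}$. Moreover $\sum m_iw_i^2\le CN$, so
that $\sum m_i\abs{w_i}\le CN$. Theorem~\ref{thm:avg} now follows from
$v_i-u_i=w_i+z_i$ and
\[
 m_iv_i^2-m_iu_i^2-\theta_i=(m_iw_i^2-P_ir_i)+P_i\rho_i+2m_iu_iw_i
 +m_iz_i(2u_i+2w_i+z_i).
\]

\section{Proof of the main result on the Euler equations}\label{sct:euler}

We need a slow solution of Equation~\eqref{eq:avg} close to the given
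regular solution. The masses are too irregular for us to differentiate
with respect to the label, so we differentiate only in time. To obtain
initial data whose time derivatives are bounded, we start the chain
from rest at $\tau=-1$ and drive it to the desired state.

\subsection{Construction of the averaged solution}

Extend $\spr$ to a positive function in
$\mathcal{C}^5([-1,T];\mathcal{C}^{1,1}[0,1])$ that is constant for
$\tau\le-1/2$. This can be done with a Taylor polynomial and a cutoff.
If $\spr$ is constant for $\tau$ near $0$, extend it by that constant.
On $[-1,T]$ put
\[
 \sr=(A/\spr)^{1/3},\qquad\su=\int_0^x\partial_\tau\sr\,dy,\qquad
 p_*=\spr(\cdot,1),\qquad
 \mathsf{f}=\partial_\tau\su+\partial_x\spr/\bar m .
\]
The force $\mathsf{f}$ has three bounded derivatives in $\tau$. It
vanishes for $\tau\le-1/2$ and for $\tau\ge0$.

If $A$ is Lipschitz, let $A_i=A(\eps i)$. Otherwise, sample a
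mollification of $A$ with Lipschitz constant $\cO(\Lambda)$. In either
case we can arrange that
\[
 \zeta_N:=\delta_N+\|A_{\lceil Nx\rceil}-A(x)\|_{L^2[0,1]}\to0,
\]
and $\zeta_N\le C\delta_N$ in the first case.

In this section primes and superscripts $(j)$ denote derivatives in
$\tau$, and $\langle a\rangle=\eps\sum_ia_i$. With
$\mathsf{f}_i=\mathsf{f}(\tau,\eps i)$, solve
\begin{equation}\label{eq:forced}
 \ell_i'=N(u_i-u_{i-1}),\qquad
 m_iu_i'=N(P_i-P_{i+1})+m_i\mathsf{f}_i,\qquad P_i=A_i\ell_i^{-3},
\end{equation}
with $u_0=0$ and $P_{N+1}=p_*$, starting from $u_i=0$ and $P_i=p_*$ at
$\tau=-1$. The solution is stationary until $\tau=-1/2$. For
$\tau\ge0$ it solves Equation~\eqref{eq:avg}.

\begin{lem}\label{lem:chain}
For large $N$ this solution exists on $[-1,T]$. It is slow for
$\tau\ge0$, and uniformly in $\tau$,
\begin{equation}\label{eq:close}
 \eps\sum_i\Bigl(m_i\bigl(u_i-\su(\tau,\eps i)\bigr)^2
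 +\bigl(P_i-\spr(\tau,\eps i)\bigr)^2\Bigr)\le C\zeta_N^2 .
\end{equation}
\end{lem}

\begin{proof}
We work on the largest interval $[-1,\tau_N]\subset[-1,T]$ on which,
for all $i$,
\begin{equation}\label{eq:boot}
 \abs{P_i-\spr(\tau,\eps i)}\le\tfrac12\min\spr,\qquad
 \abs{P_i'-\partial_\tau\spr(\tau,\eps i)}\le1 .
\end{equation}
Let $h_i=\ell_i/(3P_i)$, so that $\ell_i'=-h_iP_i'$. Then $h_i$,
$1/h_i$ and $h_i'$ are bounded. Let $Q_i=P_i-p_*$. From
\eqref{eq:forced},
\begin{equation}\label{eq:sums}
 u_i=\eps\sum_{l\le i}\ell_l',\qquad
 Q_i=\eps\sum_{l\ge i}m_l(u_l'-\mathsf{f}_l).
\end{equation}

For $j=2,3$ set $E_j=\langle m(u^{(j)})^2+h(Q^{(j)})^2\rangle$, which
vanishes at $\tau=-1$. Since $u_0=Q_{N+1}=0$, summation by parts gives
\[
 E_j'=2\bigl\langle Q^{(j)}(\ell^{(j+1)}+hQ^{(j+1)})\bigr\rangle
 +2\langle mu^{(j)}\mathsf{f}^{(j)}\rangle
 +\langle h'(Q^{(j)})^2\rangle .
\]
When we differentiate $\ell_i=(A_i/P_i)^{1/3}$, the highest derivatives
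in the first bracket cancel:
\[
 \abs{\ell_i'''+h_iQ_i'''}\le C(1+\abs{Q_i''}),\qquad
 |\ell_i^{(4)}+h_iQ_i^{(4)}|\le C(1+\abs{Q_i'''}+\abs{Q_i''}^2).
\]
Hence $E_2'\le C(1+E_2)$, and $E_2\le C$. By \eqref{eq:sums},
$\max_i\abs{Q_i''}\le C(1+E_3^{1/2})$, and therefore
\[
 \langle\abs{Q'''}\abs{Q''}^2\rangle
 \le CE_3^{1/2}E_2^{1/2}\max_i\abs{Q_i''}\le C(1+E_3).
\]
Thus $E_3'\le C(1+E_3)$, and $E_3\le C$. Now \eqref{eq:sums} shows that
$P_i''$, $u_i$, $u_i'$ and $u_i''$ are uniformly bounded. By
\eqref{eq:forced},
$\abs{P_{i+1}-P_i}+|P_{i+1}'-P_i'|\le C\eps m_i$. These are the bounds
\eqref{eq:slow}.

Next we compare the solution with
\[
 \tilde u_i=\su(\tau,\eps i),\qquad
 \tilde P_i=p_*-\frac{\eps}{\bar m}\sum_{l\ge i}m_l\,
 \partial_x\spr(\tau,\eps l).
\]
This pair satisfies the second equation in \eqref{eq:forced} exactly.
By \eqref{eq:abel}, $\tilde P_i$ and $\tilde P_i'$ differ from $\spr$
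and $\partial_\tau\spr$ at $x=\eps i$ by $\cO(\delta_N)$. The quantity
$E_0=\langle m(u-\tilde u)^2+h(P-\tilde P)^2\rangle$ vanishes at
$\tau=-1$ and satisfies
\[
 E_0'=-2\langle(P-\tilde P)R\rangle+\langle h'(P-\tilde P)^2\rangle,
 \qquad R_i=N(\tilde u_i-\tilde u_{i-1})+h_i\tilde P_i' .
\]
The first term of $R_i$ is the mean of
$-\frac13A^{1/3}\spr^{-4/3}\partial_\tau\spr$ over
$[\eps(i-1),\eps i]$, while $h_i=\frac13A_i^{1/3}P_i^{-4/3}$. Hence
$\langle R^2\rangle\le C(E_0+\zeta_N^2)$. Gronwall's inequality gives
$E_0\le C\zeta_N^2$, which proves \eqref{eq:close} on $[-1,\tau_N]$.

Finally, $\abs{P_i-P_l}\le C(\eps\abs{i-l}+\delta_N)$, so
\eqref{eq:close} implies that $P_i-\spr(\tau,\eps i)\to0$ uniformly.
These differences have bounded second derivatives in $\tau$, and
$\tau_N\ge-1/2$, so their first derivatives also tend to zero
uniformly. For large $N$ both inequalities in \eqref{eq:boot} are then
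strict, and $\tau_N=T$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:euler}}

For part (a), take the local Gibbs state with parameters
$(P_i,u_i,\theta_i)$ at $\tau=0$. They converge as required by
\eqref{eq:close}, and \eqref{eq:prepared} is trivial. By
\eqref{eq:close} and \eqref{eq:abel},
\[
 \eps\sum_{i\le Nx}\bigl(\ell_i,\ m_iu_i,\ \tfrac12m_iu_i^2+\tfrac12\theta_i\bigr)
 =\int_0^x(\sr,\bar m\su,\se)\,dy+\cO(\zeta_N)
\]
uniformly in $\tau$ and $x$. Theorem~\ref{thm:avg} now gives
\eqref{eq:limit}, with the stated rate.

For part (b), let the parameters be the values of the initial data at
$x=\eps i$. If $\spr$ is constant for $\tau$ near $0$, the chain is
stationary until $\tau=0$, and these are the parameters just used. If
$\delta_N=\cO(N^{-1/4})$, then by \eqref{eq:close} the sum in
\eqref{eq:prepared} is $\cO(N\delta_N^2)=\cO(N^{1/2})$, and
Theorem~\ref{thm:avg} applies again.

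\section{Appendix to Section \ref{sct:proof}}\label{sct:appendix}

\paragraph*{Proof of Lemma \ref{lem:liouville}:}

Let $\Psi=\sum_i\beta_ie_i$, regarded as a function of $(t,r,v)$, and
let $\nu_t$ be the probability measure
$\mathcal{Z}^{-1}e^{-\Psi}\,dr\,dv$. The map $(r,v)\mapsto(r,w)$ has
Jacobian one. Under $\nu_t$ the variables $r_i$ and $w_i$ are therefore
all independent, $r_i$ is exponential with mean $\ell_i$, and $w_i$ is
centered Gaussian with variance $\theta_i/m_i$. The constant
$\mathcal{Z}$ does not depend on $t$, because $\theta_i\ell_i^2=A_i$.

\emph{An energy cutoff.} Let $\mathcal{E}=\sum_i(r_i+m_iv_i^2)$. The
time derivative of $\frac12\sum m_iv_i^2+p_*q_N$ is $\eps p_*'q_N$, so
$\mathcal{E}(t)\le C\mathcal{E}(0)$. By Chebyshev's inequality there is
a constant $C_1$ such that $\sup_t\mathcal{E}(t)\le C_1N$ with
$\mu$-probability tending to one. Put
$\Omega'=\{\mathcal{E}\le(C_1+1)N\}$.

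\emph{Exponential moments.} We claim that if $c$ is small, then
$Z=cY+\abs{\Phi-\Psi}$ satisfies
\begin{equation}\label{eq:moment}
 \int_{\Omega'}e^Z\,d\nu_t\le e^{CK}\qquad\text{for every }t .
\end{equation}
By H\"older's inequality we may treat the following groups of terms
separately.

(i) If $B$ has at most $n$ labels and $\sum_Bm_i\le Cn$, then the
partial sums of $w_i$ and $m_iw_i$ in $B$ are Gaussian with variance at
most $Cn$. To those of $\rho_i$ and $m_iw_i^2-P_ir_i$ we apply
\eqref{eq:bernstein}. A union bound gives
$\int e^{cU_n(B)}d\nu_t\le Cn^2$. This covers $U_N([1,N])$ and, by
separation, each $U_n(B^\pm_{k,n})$. Also
$\int e^{cm_kw_k^2}d\nu_t\le C$. For one piston, these $\cO(\log N)$
terms depend on disjoint sets of labels in its window. The windows are
intervals with overlap at most $C_0$, so they can be divided into at
most $C_0$ families of disjoint windows. By independence, each family
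contributes at most $\exp(CN^{4/9}\log^2N)\le e^{CK}$.

(ii) We have $\sum_k\eps m_kX\le CX$. By \eqref{eq:coeff},
\[
 N^2b_i=\sum_{j\le i}\cO(1)\rho_j+\sum_{j<i}\cO(m_j)w_j
\]
with deterministic coefficients. The second sum is Gaussian with
variance at most $CN$. On $\Omega'$ the first sum is $\cO(N)$, and in
this range \eqref{eq:bernstein} gives a Gaussian tail with variance
$\cO(N)$. Hence $\int_{\Omega'}e^{cX}d\nu_t\le CN$.

(iii) The variable $b_i$ depends only on the gaps and on the $w_j$ with
$j<i$. Integrating out $w_N,\dots,w_1$ in this order, we find that for
every real $\lambda$,
\[
 \int\exp\Bigl(\lambda S_2-\tfrac12\lambda^2N^2
 \sum_i\hat\beta_i^2m_i\theta_ib_i^2\Bigr)d\nu_t=1 .
\]
The subtracted term is at most $C\lambda^2X$. The Cauchy--Schwarz
inequality and (ii) give $\int_{\Omega'}e^{c\abs{S_2}}d\nu_t\le CN$.

(iv) By \eqref{eq:step}, $S_1$ and $\Phi-\Psi$ have the form
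$\sum d_ie_i$ with $\abs{d_i}\le C\Lambda N^{-1/4}\to0$. The $e_i$ are
independent and centered, with uniformly exponential tails. So for each
fixed $\lambda>0$, the integral of $e^{\lambda\abs{\sum d_ie_i}}$ is at
most $2\exp(C\lambda^2\Lambda^2N^{1/2})$. Since $\Lambda^2\le\log N$,
this completes the proof of \eqref{eq:moment}.

\emph{All times at once.} Let $\chi$ be a Lipschitz function of
$\mathcal{E}/N$, with values in $[0,1]$, that equals one when
$\mathcal{E}\le C_1N$ and vanishes outside $\Omega'$. Put
$g=\chi e^{Z-\Psi}$. On $\Omega'$ all coordinates are $\cO(N)$. The
functions $Z$ and $\Psi$ are built from polynomials in these
coordinates by taking sums, products, maxima and minima. Their
coefficients and the time derivatives of these coefficients are at most
$N^C$, by \eqref{eq:avg} and \eqref{eq:slow}. Thus $g$ and its local
Lipschitz constant in $(t,r,v)$ are bounded by
$N^Ce^{Z-\Psi}1_{\Omega'}$.

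Along an orbit, $\sup_tg$ is at most the initial value of $g$, plus the
integral of $\abs{dg/dt}$ between collisions, plus the sum of the values
of $g$ just after collisions. Integrate this inequality over initial
conditions with respect to Lebesgue measure, which is invariant. The
flux through the face $\{r_i=0\}$ has density $\abs{v_i-v_{i-1}}$, so
the collisions contribute at most
\[
 \sum_i\int_0^{T/\eps}\!\!dt\int_{\{r_i=0\}}\abs{v_i-v_{i-1}}\,g
 \ \le\ N^C\sum_i\int_0^{T/\eps}\!\!dt\int_\Omega\abs{\partial_{r_i}g}.
\]
It follows from \eqref{eq:moment} that
\[
 \int e^{\Psi(0)}\sup_tg\ d\nu_0
 =\mathcal{Z}^{-1}\int\sup_tg\ dr\,dv
 \le N^C\sup_t\int_{\Omega'}e^Z\,d\nu_t\le e^{CK}.
\]
By Markov's inequality, outside a set of $\nu_0$-measure at most
$e^{-K}$ we have $\chi e^{Z(t)-\Psi(t)+\Psi(0)}\le e^{CK}$ for all $t$.

\emph{Passing to $\mu$.} Let $\ell_i^0=\theta_i^0/P_i^0$. Compare first
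the laws of the gaps, and then the conditional laws of the velocities.
With all other quantities evaluated at $t=0$, this gives
\[
 H(\mu|\nu_0)\le C\sum_i\Bigl((\ell_i^0-\ell_i)^2+(\theta_i^0-\theta_i)^2
 +m_i(u_i^0-u_i)^2+m_i\int z_i^2\,d\mu\Bigr).
\]
Here $\int z_i^2\,d\mu\le C\eps(1+\sum_j(\ell_j^0-\ell_j)^2)$, so
$H(\mu|\nu_0)=\cO(N^{1/2})$ by \eqref{eq:prepared}. By
\eqref{eq:entropy}, the exceptional set has $\mu$-measure
$\cO(1/\log N)$. Therefore, with $\mu$-probability tending to one,
\[
 cY(t)+\abs{\Phi(t)-\Psi(t)}\le\Psi(t)-\Psi(0)+CK\qquad\text{for all }t.
\]
At $t=0$ this gives $\abs{\Phi(0)-\Psi(0)}\le CK$, and the lemma
follows.\qed

\bigskip
We turn to Lemma~\ref{lem:piston}. Fix a piston $k$, and consider the
path $\xi=(G_k,G_{k+1},m_kz_k)$ in $\mathbb{R}^3$. For $n\le n_k$ put
\[
 V_n=\sum_{n'\le n}(n'/n)^{1/2}\,U_{k,n'}+\frac n{m_k}Y_k .
\]
Summing geometric series, we get
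\begin{equation}\label{eq:hardy}
 \sum_{n\le n_k}V_n\le CY_k .
\end{equation}
We first show that $V_n$ controls the increments of $\xi$ over times of
order $n$. This is a local, quantitative virial theorem.

\begin{lem}\label{lem:virial}
Let $n$ be a power of two with $4\le n\le n_k$, and let
$0\le s\le s'\le T/\eps$ with $s'-s\le n$. Then
\[
 \abs{\xi(s')-\xi(s)}^2\wedge n^2\le C\Theta,\qquad
 \Theta:=nV_n(s)+nV_n(s')+\int_s^{s'}V_n\,dt .
\]
\end{lem}

\begin{proof}
We may assume that $\Theta\le c_1n^2$ for a small constant $c_1$, since
otherwise the claim is trivial. By \eqref{eq:rdot} and $m_k<N$,
\begin{equation}\label{eq:zdot}
 (m_k\dot z_k)^2\le C\eps^2m_kY_k\le CY_k/m_k\le CV_n/n .
\end{equation}
With the Cauchy--Schwarz inequality, this handles the third component.

Consider $G_{k+1}$. Let $S=[mw]_{(k,k+2n)\cap[1,N]}$. Splitting this
interval into the sets $B^+_{k,n'}$ gives
$S\le\sum_{n'\le n}(n'U_{k,n'})^{1/2}$. Hence
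\begin{equation}\label{eq:S}
 S^2\le CnV_n,\qquad\text{and also}\qquad
 n^2\max_ib_i^2\le\eps X\le V_n/n .
\end{equation}
It suffices to find $\Pi$ and $f$ such that, on $[s,s']$,
\begin{equation}\label{eq:decomp}
 dG_{k+1}=d\Pi+f\,dt,\qquad\abs\Pi\le CS,\qquad
 \abs f\le C\bigl((V_n/n)^{1/2}+V_n/n\bigr).
\end{equation}
Indeed, the increment of $G_{k+1}$ is then at most
$C(\Theta^{1/2}+\Theta/n)\le C\Theta^{1/2}$.

If $k+2n-1>N$, take $\Pi=\sum_{i>k}m_iw_i$. Since $G_{N+1}=0$, we have
$f=\sum_{i>k}m_i(\sigma_iw_i+b_i)$. By \eqref{eq:abel} and separation,
$\abs f\le C(\eps S+n\max_i\abs{b_i})$, and \eqref{eq:decomp} follows
from \eqref{eq:S}.

Otherwise $B=B^+_{k,n}$ has $n$ labels. Let $\Gamma$ and $\Delta$ be as
in \eqref{eq:U} for this interval. For $j\in B$ let $\psi_j$ be
proportional to the distance from $j$ to the nearer endpoint of $B$.
Set $\psi_j=0$ outside $B$, and normalize so that $\sum\psi_j=1$. Then
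$\|\psi\|\le C/n$ and $\|(\psi_j-\psi_{j+1})_j\|\le C/n^2$. For $i>k$
define
\[
 L=\sum_j\psi_jr_j,\qquad\phi_i=\frac1L\sum_{j>i}\psi_jr_j,\qquad
 a_i=\sum_{j\ge i}(\psi_j-\psi_{j+1})w_j,\qquad a=a_{k+1}.
\]
By \eqref{eq:abel}, $\abs{a_i}\le C\Gamma/n$.

We check that $L\ge c$ on $[s,s']$. Since $V_n(s)\le c_1n$, we have
$L(s)\ge\min_j\ell_j-C\Delta(s)\ge\frac12\min_j\ell_j$. By
\eqref{eq:rdot}, $\dot L=a+\sum_j\psi_j\sigma_jr_j\ge-\abs a-C\eps L$.
Finally, $\Gamma^2\le V_n/n$ implies that
$\int_s^{s'}\abs a\,dt\le C\Theta^{1/2}/n\le Cc_1^{1/2}$. Since
$\eps n\le1$, the lower bound holds if $c_1$ is small.

Now take $\Pi=\sum_{i>k}\phi_im_iw_i$. The weights $\phi_i$ equal one
to the left of $B$ and decrease to zero inside $B$, so $\abs\Pi\le CS$.
They are the analogue of the angle variables in~\cite{Wr06}. They agree
for two particles in contact, and so by \eqref{eq:G},
\[
 \sum_{i>k}\phi_i(dG_i-dG_{i+1})
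 =dG_{k+1}-\frac1L\sum_i\psi_ir_i\,dG_i
 =dG_{k+1}+\frac1L\sum_i\psi_iP_ir_i\,dt .
\]
By \eqref{eq:rdot},
\[
 \dot\phi_i=\frac{a_i-\phi_ia-\psi_iw_i}L+\omega_i,\qquad
 \omega_i=\frac1L\Bigl(\sum_{j>i}\psi_j\sigma_jr_j
 -\phi_i\sum_j\psi_j\sigma_jr_j\Bigr).
\]
Thus the identity in \eqref{eq:decomp} holds with
\[
 f=\frac1L\sum_{i\in B}\psi_i(m_iw_i^2-P_ir_i)
 -\frac1L\sum_{i\in B}(a_i-\phi_ia)m_iw_i
 +\sum_{i>k}(\phi_i\sigma_i-\omega_i)m_iw_i+\sum_{i>k}\phi_im_ib_i ,
\]
where we used that $a_i-\phi_ia=0$ outside $B$. The first term is at
most $C\Delta$ in absolute value. Since
$\sum_Bm_iw_i^2\le Cn(1+\Delta)$ and $\sum_Bm_i\le Cn$, the second is
at most $C\Gamma(1+\Delta)^{1/2}\le C(\Gamma+\Gamma^2+\Delta)$. The
coefficients in the third vanish to the right of $B$, and
$\|\phi\sigma-\omega\|\le C\eps$, so this term is at most $C\eps S$.
The fourth is at most $Cn\max_i\abs{b_i}$. Now \eqref{eq:S} and
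$\Gamma^2+(\Delta\wedge\Delta^2)\le V_n/n$ give \eqref{eq:decomp}.

For $G_k$, use $B=B^-_{k,n}$, which has $n$ labels because $m_k<k$.
Take $\phi_i=L^{-1}\sum_{j\le i}\psi_jr_j$ and
$\Pi=-\sum_{i<k}\phi_im_iw_i$. Sum over $j<i$ in $a_i$ and over
$j\le i$ in the first part of $\omega_i$, and let $a=a_k$. Then
$\dot\phi_i=(a_i-\phi_ia+\psi_iw_i)/L+\omega_i$. The first term of $f$
is unchanged, the other three change sign, and the estimates are the
same.
\end{proof}

\paragraph*{Proof of Lemma \ref{lem:piston}:}

By \eqref{eq:G}, $m_kw_k$ differs from $G_k-G_{k+1}-m_kz_k$ by a
constant. Hence $m_kJ_k$ is essentially an area swept out by the path
$\xi$. We estimate it by repeated subdivision, as in Young's
construction of the Stieltjes integral~\cite{Yo36}.

Extend $\xi$, $w_k$, $Y_k$ and $V_n$ from $[0,t]$ to $\mathbb{R}$ by
their values at the endpoints. Lemma~\ref{lem:virial} remains true for
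the extended functions. For $I=(s,s']$ write $\xi(I)=\xi(s')-\xi(s)$
and
\[
 \mathcal{A}(I)=\int_Im_k\bigl(w_k^\circ-w_k(s)\bigr)\,dG_{k+1},\qquad
 \mathcal{Q}(I)=\abs{\xi(I)}^2\wedge\abs I^2 .
\]
If $I'$ and $I''$ are the two halves of $I$, then
\begin{equation}\label{eq:area}
 \abs{\mathcal{A}(I)-\mathcal{A}(I')-\mathcal{A}(I'')}
 \le C\abs{\xi(I')}\abs{\xi(I'')},\qquad
 \abs{\mathcal{A}(I)}\le C(\mathrm{Var}_I\,\xi)^2 .
\end{equation}
Collisions can only push, so $dG_i\ge-C\,dt$. Also
$\abs{m_k\dot z_k}\le C$, by \eqref{eq:zdot} and the hypothesis.
Consequently
\begin{equation}\label{eq:var}
 \mathrm{Var}_I\,\xi\le C(\abs{\xi(I)}+\abs I).
\end{equation}

Let $I_0$ be any interval of length $n_k$. For this interval
$\Theta\le Cc_*n_k^2$, so Lemma~\ref{lem:virial} shows that
$\abs{\xi(I_0)}\le\abs{I_0}$ if $c_*$ is small. Starting from $I_0$,
bisect an interval $I$ whenever $\abs I>4$ and
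$\abs{\xi(I)}\le\abs I$. Every interval $I$ so produced satisfies
$\mathrm{Var}_I\,\xi\le C\abs I$, by \eqref{eq:var} applied to its
parent. In particular $\abs{\xi(I)}^2\le C\mathcal{Q}(I)$. If the
process stops at $I$, then $\abs{\mathcal{A}(I)}\le C\abs I^2$, and
either $\abs I=4$ or $\abs I^2=\mathcal{Q}(I)$. So \eqref{eq:area}
gives
\[
 \abs{\mathcal{A}(I_0)}\le C\Bigl(n_k+\sum_{I\subset I_0}\mathcal{Q}(I)\Bigr),
\]
where the sum runs over all dyadic subintervals of $I_0$ of length at
least $4$, including $I_0$. If $s$ is the left endpoint of $I_0$, then
$m_k\abs{w_k(s)}\abs{\xi(I_0)}\le m_kY_k(s)+\mathcal{Q}(I_0)$.
Therefore
\begin{equation}\label{eq:block}
 m_k\Bigl|\int_{I_0}w_k^\circ\,dG_{k+1}\Bigr|
 \le C\Bigl(n_k+m_kY_k(s)+\sum_{I\subset I_0}\mathcal{Q}(I)\Bigr).
\end{equation}

Partition $\mathbb{R}$ into intervals of length $n_k$, sum
\eqref{eq:block} over those that meet $[0,t]$, and average over all
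translates of the partition. The first two terms contribute at most
\[
 C\Bigl(\int_0^t(1+Y_k)\,ds+m_k\bigl(1+Y_k(0)\bigr)\Bigr).
\]
By Lemma~\ref{lem:virial}, the subintervals of length $n$ contribute at
most
\[
 \frac Cn\int_{-n}^t\mathcal{Q}\bigl((s,s+n]\bigr)\,ds
 \le C\Bigl(\int_0^tV_n\,ds+nV_n(0)+nV_n(t)\Bigr).
\]
Sum over $n\le n_k$ using \eqref{eq:hardy}, and divide by $m_k$.\qed

\end{document}
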